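\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Mass}{Mass}
\DeclareMathOperator{\Size}{Size}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Sph}{\mathbf S}
\newcommand{\B}{\mathbf B}
\newcommand{\C}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\pr}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}

\title{The Cartan--Hadamard inequality for arbitrary complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

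\begin{document}

\begin{abstract}
We show that every $m$-dimensional complex of area $|\Sph^m|R^m$ in a complete CAT(0) space, $m\geq2$, can be contracted to a point so that each simplex sweeps out a volume of at most $R/(m+1)$ times its own area, up to an arbitrarily small error. This localizes the sharp isoperimetric inequality of Cartan--Hadamard manifolds, and extends it to surfaces which need not be closed or orientable. It also gives the sharp filling inequality with coefficients in any normed abelian group. The main step is a mean curvature inequality for singular surfaces of variable tension, which we apply to the limit of a minimizing sequence of homotopies.
\end{abstract}

\maketitle

\section{Introduction}

A CAT(0) space $X$ is a geodesic metric space, always assumed here to be complete, whose triangles are at least as thin as Euclidean ones. The Riemannian examples are the Cartan--Hadamard manifolds. Let $\B^{m+1}$ be the Euclidean unit ball, with boundary $\Sph^m$. The Euclidean isoperimetric inequality for a domain $\Omega$ of dimension $m+1$ may be written as
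\begin{equation}\label{eq:classical}
|\Omega|\leq\frac{R}{m+1}\,|\partial\Omega|,
\qquad\text{where}\qquad |\partial\Omega|=|\Sph^m|R^m .
\end{equation}
In a round ball this relation holds piece by piece, since the cone over any part of the boundary has $R/(m+1)$ times the area of that part. We prove that this stronger form persists for every complex in every CAT(0) space.

Let $P$ be a finite simplicial complex of dimension at most $m$, and $f\colon P\to X$ be Lipschitz. A \emph{contraction} of $f$ is a Lipschitz homotopy $F\colon[0,1]\times P\to X$ from $f$ to a constant map. For an $m$-simplex $\sigma$ of $P$, let $|f|_\sigma$ be the $m$-volume, or \emph{area}, of $f$ on $\sigma$. Let $|F|_\sigma$ be the $(m+1)$-volume of $F$ on $[0,1]\times\sigma$, which we call the volume \emph{swept} by $\sigma$. Both are counted with multiplicity.

\begin{theorem}\label{thm:main}
Let $X$ be a CAT(0) space, $m\geq2$, and $f\colon P\to X$ be as above, with total area $\sum_\sigma|f|_\sigma=|\Sph^m|R^m$. Then for every $\eps>0$ there is a contraction $F$ of $f$ such that
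\begin{equation}\label{eq:main}
|F|_\sigma\leq\frac{R}{m+1}\,|f|_\sigma+\eps
\end{equation}
for every $m$-simplex $\sigma$ of $P$.
\end{theorem}

The complex may be subdivided as finely as we wish. If $P$ triangulates the boundary of a smooth bounded domain $\Omega$ in a Cartan--Hadamard manifold, then $F$ covers $\Omega$, and summing \eqref{eq:main} gives \eqref{eq:classical}. Sets of finite perimeter follow by approximation. Round spheres show that the constant is optimal.

Inequality \eqref{eq:classical}, known as the Cartan--Hadamard conjecture, is due to Weil \cite{weil}, Kleiner \cite{kleiner}, and Croke \cite{croke} in dimensions $2$, $3$, and $4$. Chen--Ghomi--Wang proved it in dimension $5$ \cite{CGW5}, and then up to dimension $9$ \cite{CGW9}. OpenAI \cite{OAI1} settled all dimensions, together with the hyperbolic version; see also Agnoletto--Da~Silva--Nardulli--Resende \cite{ADNR}. The results closest to ours are the sharp filling inequality for integral cycles in proper CAT(0) spaces, by OpenAI \cite{OAI2}, and its extension to all CAT(0) spaces, with rigidity, by Lytchak \cite{lytchak}. These were preceded by Almgren \cite{almgren} in Euclidean space and Schulze \cite{schulze} for $2$-cycles in Cartan--Hadamard manifolds.

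The theorems in \cite{OAI2,lytchak} bound the total mass of a filling of one oriented cycle. They do not apply, for instance, to a projective plane, and they do not control how the filling is distributed over the cycle. As far as we know, the local bound \eqref{eq:main} is new even in Euclidean space. It shows that one homotopy fills all the cycles carried by $P$ at once. For a Lipschitz singular chain $T=\sum g_if_i$, with nonzero coefficients $g_i$ in a normed abelian group, set $\Mass T\coloneqq\sum|g_i|\,|f_i|$ and $\Size T\coloneqq\sum|f_i|$, where $|f_i|$ is the volume of the singular simplex $f_i$. Let
$$
\gamma\coloneqq\frac{1}{(m+1)|\Sph^m|^{1/m}}.
$$

\begin{corollary}\label{cor:chains}
Let $T$ be a Lipschitz $m$-cycle in a CAT(0) space, $m\geq2$, with coefficients in any normed abelian group. Then for every $\eps>0$ there is a Lipschitz chain $S$ with $\partial S=T$ and
$$
\Mass S\leq\gamma\,(\Size T)^{1/m}\Mass T+\eps .
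$$
\end{corollary}

For coefficients in $\Z$ or $\Z/p$ we have $\Size T\leq\Mass T$. So, for Lipschitz cycles, this refines the inequality of \cite{OAI2,lytchak} and extends it to cycles mod $p$. In Euclidean space, sharp inequalities involving size, and other coefficient groups, go back to Almgren \cite{almgren}.

Our proof follows the variational scheme of \cite{almgren,OAI2,lytchak}. To control all simplices at once we minimize a sum of exponentials of their errors in \eqref{eq:main}. This assigns a different surface tension to each simplex. If the theorem fails, a minimizing sequence of homotopies converges to a singular surface $\Gamma$ in equilibrium under a variable tension (Section~\ref{sec:limit}). The main step is to show that the normalized mean curvature $H$ of such a surface satisfies
$$
\int_\Gamma |H|^m\geq|\Sph^m|,
$$
where the integral is taken with respect to \emph{unweighted} area (Theorem~\ref{thm:H}). The arithmetic--geometric mean inequality then gives a contradiction (Section~\ref{sec:proof}).

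The radial deformations in Section~\ref{sec:deformations} come from \cite{OAI2,lytchak}. So does the central idea of Section~\ref{sec:H}, which is to concentrate a solution of a Yamabe-type equation at a point and follow a monotone quantity. In those works the solution is a minimizer, obtained from an almost Euclidean isoperimetric inequality on $\Gamma$. With variable tension that inequality no longer supplies the sharp local Sobolev constant. We use subsolutions instead, which need only a bound on the density of $\Gamma$, and a different choice of the point. Related Sobolev inequalities for smooth submanifolds appear in \cite{OAI1,case-mengesha,chen-ma}.

\section{Deformations of Complexes}\label{sec:deformations}

All maps and homotopies of complexes below are Lipschitz. We write $r_y\coloneqq\dist(y,\cdot)$, or just $r$ when $y$ is understood, and $B_t(y)\coloneqq\{r_y\leq t\}$. These balls are convex, and hence are CAT(0) spaces.

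\subsection{Lipschitz maps}
At almost every point $u$ of an $m$-simplex there is a nonnegative quadratic form $\mathsf g_f$ with $\dist(f(u),f(u+e))^2=\mathsf g_f(e,e)+o(|e|^2)$; see \cite{kirchheim} and \cite[\S2]{lytchak}. Integrals over $\sigma$ are taken with respect to $\sqrt{\det\mathsf g_f}\,du$, so $|f|_\sigma=\int_\sigma1$. If $\phi$ is a Lipschitz function on $X$, we write $\phi$ also for $\phi\circ f$. Then $d\phi^2\leq\Lip(\phi)^2\,\mathsf g_f$, and the gradient $\nabla\phi$ is defined wherever $\mathsf g_f$ is nondegenerate.

Let $\mu_f$ be the image under $f$ of the area measure of $P$. By the area formula and density theorem of Kirchheim \cite{kirchheim},
\begin{equation}\label{eq:kirchheim}
\liminf_{t\to0}t^{-m}\mu_f(B_t(x))\geq|\B^m|
\qquad\text{for $\mu_f$-almost every $x$}.
\end{equation}
A map which factors through a complex of lower dimension has zero volume.

\subsection{Radial deformations}
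Parts (i) and (ii) of the next lemma are as in \cite[\S5]{lytchak}. Here $m\geq1$ is arbitrary.

\begin{lemma}\label{lem:radial}
Let $f\colon P\to X$, $y,z\in X$, and $r=r_y$.
\begin{enumerate}
\item[(i)] When $f$ is moved along geodesics to $y$, the simplex $\sigma$ sweeps at most $\int_\sigma r/(m+1)$. When $f$ is moved to its nearest point projection on $B_t(y)$, $\sigma$ sweeps at most $\int_\sigma(r-t)_+$, and its area does not increase.
\item[(ii)] Let $g\geq0$ be a bounded Lipschitz function on $X$. When each point is moved toward $y$ through the distance $tgr$, where $0\leq t\leq1/C$, the volume swept by $\sigma$ and the change in its area are at most
$$
t\int_\sigma gr\sqrt{1-|\nabla r|^2}
\qquad\text{and}\qquad
-t\int_\sigma\big(mg+r\langle\nabla r,\nabla g\rangle\big)+Ct^2|f|_\sigma
$$
respectively. Here $C$ depends only on $m$ and bounds for $g$, $\Lip(g)$, and $r$.
\item[(iii)] Almost everywhere, $r_z-r_z(y)\leq r\big(|\nabla r_z|+\sqrt{1-|\nabla r|^2}\,\big)$.
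\end{enumerate}
\end{lemma}

\begin{proof}
For $0\leq\alpha\leq1$, let $\alpha x$ be the point of the segment $yx$ at distance $\alpha r(x)$ from $y$. With $r=r(x)$ and $r'=r(x')$, triangle comparison gives
\begin{equation}\label{eq:comparison}
\dist(\alpha x,\alpha'x')^2\leq\alpha\alpha'\big(\dist(x,x')^2-(r-r')^2\big)+(\alpha r-\alpha'r')^2 .
\end{equation}
So a homotopy $F(s,u)=\alpha(s,u)f(u)$ satisfies
$\mathsf g_F\leq\alpha^2(\mathsf g_f-dr^2)+d(\alpha r)^2$.
Taking determinants,
$$
\sqrt{\det\mathsf g_F}\leq\alpha^m\,r\,|\partial_s\alpha|\sqrt{1-|\nabla r|^2}\,\sqrt{\det\mathsf g_f}.
$$
This gives all three bounds on swept volume. The projection in (i) is $1$-Lipschitz. For the area in (ii), put $\alpha=1-tg$ and expand the determinant of $\alpha^2\mathsf g_f+2\alpha r\,d\alpha\,dr+r^2d\alpha^2$ in $t$.

For (iii), let $x=f(u)\neq y$ and $x'=f(u-s\nabla r)$. By \eqref{eq:comparison}, the distance from $x'$ to $(1-s/r)x$ is at most $s\sqrt{1-|\nabla r|^2}+o(s)$. Since $r_z$ is convex and $1$-Lipschitz,
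$$
r_z(x')\leq r_z(x)-\frac sr\big(r_z(x)-r_z(y)\big)+s\sqrt{1-|\nabla r|^2}+o(s).
$$
Also $r_z(x')\geq r_z(x)-s|\nabla r_z|+o(s)$. Let $s\to0$.
\end{proof}

\subsection{Complexes in a sphere}
We prove Theorem~\ref{thm:main} by induction. So from now on $m\geq2$ is fixed and, if $m\geq3$, the theorem is assumed in dimension $m-1$. Set $\psi(\ell)\coloneqq1$ for $\ell\geq1$, $\psi(0)\coloneqq0$, and, for $0<\ell<1$,
$$
\psi(\ell)\coloneqq\ell^{1/(m-1)}\quad\text{if }m\geq3,
\qquad
\psi(\ell)\coloneqq\sqrt{1-\Big(\frac{\sin\pi\ell}{\pi\ell}\Big)^2}\quad\text{if }m=2 .
$$
Then $\psi$ is continuous and nondecreasing, $\psi(\ell)<1$ for $\ell<1$, and $\psi(\ell)\leq2\ell^{1/(m-1)}$.

\begin{lemma}\label{lem:sphere}
Let $Z$ be a finite complex of dimension at most $m-1$, with positive weights $\tau_\rho$ on its $(m-1)$-simplices $\rho$. Let $f\colon Z\to\{r_y=t\}$ have total volume at most $\ell\,|\Sph^{m-1}|t^{m-1}$. Then for every $\eps>0$ there is a contraction $F$ of $f$ in $B_t(y)$ with
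$$
\sum\tau_\rho|F|_\rho\leq\frac tm\,\psi(\ell)\sum\tau_\rho|f|_\rho+\eps .
$$
\end{lemma}

\begin{proof}
If $\ell\geq1$, use Lemma~\ref{lem:radial}(i). If $m\geq3$, use the inductive hypothesis. So let $Z$ be a graph and $0<\ell<1$, and set $c\coloneqq\sin(\pi\ell)/(\pi\ell)$. Delete the interiors of the \emph{bridges} of $Z$, i.e., the edges which lie on no cycle, and let $Z'$ be a component of what remains. Let $d$ be the path metric which $f$ induces on $Z'$, with edges of length zero collapsed. Let $L\leq2\pi\ell t$ be the length of $Z'$; we may assume $L>0$.

Fix $x\in Z'$. For almost every positive $s<\max d(x,\cdot)$, the level set $\{d(x,\cdot)=s\}$ avoids the vertices and separates $Z'$, so it has at least two points. Thus $\{d(x,\cdot)\leq s\}$ has length at least $\min\{2s,L\}$. Hence $d\leq L/2<\pi t$, and the mean of $\cos(d(x,\cdot)/t)$ with respect to length is at least
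$$
\frac2L\int_0^{L/2}\cos(s/t)\,ds\geq c .
$$
Now average over $x$ with respect to weighted length. It follows that, for some $x'\in Z'$, the weighted mean of $\cos(d(\cdot,x')/t)$ is at least $c$.

For points of $\{r_y=t\}$, the comparison angles at $y$ satisfy the triangle inequality. Indeed, if two of them have sum less than $\pi$, place the comparison triangles side by side; the segment joining the outer vertices crosses the common side, and triangle comparison applies to its two parts. Subdividing a path finely, we obtain
$\dist(f(x),f(x'))^2\leq2t^2\big(1-\cos(d(x,x')/t)\big)$.
So by \eqref{eq:comparison} the point $z\coloneqq cf(x')$ satisfies
$$
r_z(f(x))^2\leq t^2\big(1+c^2-2c\cos(d(x,x')/t)\big).
$$
Hence the weighted mean of $r_z$ on $Z'$ is at most $t\sqrt{1-c^2}=t\psi(\ell)$. By Lemma~\ref{lem:radial}(i), contracting each $Z'$ to its own point $z$ sweeps no more than the stated amount.

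Meanwhile we prolong each bridge by the paths of its endpoints. The resulting map factors through a forest. We contract the forest in itself, and move the remaining points to $y$. None of these steps sweeps any area.
\end{proof}

\subsection{Surgery}
Fix weights $\tau_\sigma>0$ on the $m$-simplices of $P$, and let $\nu_f$ be the image under $f$ of the weighted area measure.

\begin{lemma}\label{lem:surgery}
Let $y\in X$, $0<\eps<s<s'$, and $\lambda>0$. There are numbers $L,W\geq0$ with
\begin{equation}\label{eq:slice}
\lambda L+W\leq\frac{(\lambda\mu_f+\nu_f)\{s\leq r_y\leq s'+\eps\}}{s'-s}+\eps,
\end{equation}
a closed set $U$ with $f^{-1}(B_s(y))\subset U\subset f^{-1}(B_{s'+\eps}(y))$, and a homotopy from $f$ to a map $f'$, stationary outside $U$, with the following properties. If $n$, $n'$ are the weighted areas of $f$, $f'$ on $U$, then
\begin{equation}\label{eq:new}
n'\leq\frac{s'}m\,\psi\Big(\frac{L}{|\Sph^{m-1}|s^{m-1}}\Big)W+\eps(1+W).
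\end{equation}
The total swept volume is at most $Cs'(n+n')$, where $C$ depends only on the weights.
\end{lemma}

\begin{proof}
Interpolate $r$ linearly on subdivisions of $P$ with uniformly nondegenerate simplices and mesh tending to zero. The interpolants $\phi$ converge uniformly to $r$, and their differentials are bounded and converge almost everywhere. By the coarea formula, the $(m-1)$-volumes of $f$ on the level sets of $\phi$ integrate to $\int\adj(\mathsf g_f)(d\phi,d\phi)^{1/2}du$, where $\adj$ denotes the adjugate. With $dr$ in place of $d\phi$, this integrand is at most $\sqrt{\det\mathsf g_f}$.

So, after subtracting a constant, we find a piecewise linear $\phi$ with $r-\eps\leq\phi\leq r$, and a number $t\in(s,s')$ which is not the value of $\phi$ at a vertex, such that the volume $L$ and weighted volume $W$ of $f$ on $Z\coloneqq\{\phi=t\}$ satisfy \eqref{eq:slice}. Set $U\coloneqq\{\phi\leq t\}$. Project $f|_Z$ to $\{r=t\}$ and apply Lemma~\ref{lem:sphere}. This gives a contraction of $f|_Z$ in $B_{t+\eps}(y)$ whose weighted volume is at most the right side of \eqref{eq:new}.

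The polyhedron $Z$ has a piecewise linear collar in $U$ which respects the simplices of $P$. So we may write $U=(Z\times[0,2])\cup U'$, where $U'$ is a copy of $U$ attached along $Z\times\{2\}$. After a reparametrization, which sweeps no volume and preserves the areas, $f$ is constant along the fibers of the collar. Let $f'$ agree with $f$ outside $U$ and on $Z\times[0,1]$, be the above contraction on $Z\times[1,2]$, and be constant on $U'$.

Now move $(Z\times[1,2])\cup U'$ to $y$ along geodesics, and stretch $Z\times[0,1]$ over the track of $Z\times\{1\}$. This deforms $f$ and $f'$ to the same map. On $Z\times[0,1]$ the homotopies factor through an $m$-dimensional complex. Elsewhere Lemma~\ref{lem:radial}(i) bounds the swept volume.
\end{proof}

\section{Proof of the Mean Curvature Inequality}\label{sec:H}

\subsection{Overview}\label{sec:setting}
Let $\Gamma\subset X$ be compact and nonempty, and $\nu$ be a measure on $\Gamma$. In this section we assume the following.
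\begin{enumerate}
\item[(A)] For $y\in\Gamma$ and $0<s\leq1$ we have $s^m/C\leq\nu(B_s(y))\leq Cs^m$, and the density $\Theta(y)\coloneqq\lim_{s\to0}\nu(B_s(y))/(|\B^m|s^m)$ exists.
\item[(B)] There is a space $\cW\subset L^2(\nu)$ with a symmetric, pointwise nonnegative, bilinear pairing $\langle\nabla\phi,\nabla\phi'\rangle\in L^1(\nu)$, which is complete in the norm $(\int\phi^2+|\nabla\phi|^2)^{1/2}$. It contains $r_y$ for all $y\in X$, and $|\nabla r_y|\leq1$. It is closed under $\C^1$ functions of several variables with bounded derivatives, and the chain rule holds.
\end{enumerate}
Integrals are taken with respect to $\nu$ unless indicated otherwise. By (A), $\nu$ has no atoms and Lebesgue's differentiation theorem holds \cite[Thm.~1.8]{heinonen}. Approximating $t\mapsto t_+$ in (B) shows that $\phi_+\in\cW$, with $\nabla\phi_+=\1_{\{\phi>0\}}\nabla\phi$. So $\cW$ is closed under minima, and $\nabla\phi=0$ almost everywhere on $\{\phi=0\}$.

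\begin{theorem}\label{thm:H}
Let $H$ and $\tau$ be Borel functions on $\Gamma$ which lie between positive constants. Suppose that $\tau\leq\Theta$ almost everywhere, and that
\begin{equation}\label{eq:R}
\int\big(mg+r\langle\nabla r,\nabla g\rangle\big)\leq m\int Hgr\sqrt{1-|\nabla r|^2}
\end{equation}
for all $r=r_y$, $y\in X$, and all nonnegative $g\in\cW$. Then
$\int H^m/\tau\geq|\Sph^m|$.
\end{theorem}

One should think of $\nu$ as area weighted by the tension $\tau$, and of $H$ as a bound for the normalized mean curvature. For $m\geq3$ set
$$
k\coloneqq\frac{m-2}2,\qquad q\coloneqq\frac mk,\qquad\tilde\nu\coloneqq\tau^{1/k}\nu,\qquad
E(w)\coloneqq\int\Big(\frac{|\nabla w|^2}{k(k+1)}+H^2w^2\Big).
$$
Let $E(\cdot,\cdot)$ be the associated inner product, $\|\cdot\|$ be the norm of $L^q(\tilde\nu)$, and
$$
Y\coloneqq\inf\big\{E(w):w\in\cW,\ \|w\|=1\big\}.
$$
We will show that $Y\geq|\Sph^m|^{2/m}$, and then test with $w=1$.

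\subsection{Three test functions}
Since $Hr\sqrt{1-|\nabla r|^2}\leq H^2r^2/4+1-|\nabla r|^2$, \eqref{eq:R} gives
\begin{equation}\label{eq:green}
\int\big(mg|\nabla r|^2+r\langle\nabla r,\nabla g\rangle\big)\leq\frac m4\int H^2r^2g .
\end{equation}

Next let $w\in\cW$ be bounded, $D\coloneqq\eps^2+r^2$, and $g\coloneqq w^2/D$. Using
$Hr\sqrt{1-|\nabla r|^2}/D\leq H^2/4+r^2(1-|\nabla r|^2)/D^2$ in \eqref{eq:R}, we obtain
$$
m\int\frac{\eps^2w^2}{D^2}\leq\int\Big(\frac m4H^2w^2-\frac{2wr}{D}\langle\nabla r,\nabla w\rangle-(m-2)\frac{w^2r^2}{D^2}|\nabla r|^2\Big).
$$
If $m=2$, take $w=1$ and $y\in\Gamma$, and let $\eps\to0$. This gives $4\pi\Theta(y)\leq\int H^2$, as in \cite{schulze}. Hence $\int H^2\geq4\pi\esssup\tau$, which proves Theorem~\ref{thm:H} for $m=2$. From now on $m\geq3$. Completing the square then gives the Hardy inequality
\begin{equation}\label{eq:hardy}
\int\Big(\frac{2\eps}{\eps^2+r^2}\Big)^2w^2\leq E(w),
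\end{equation}
which for hypersurfaces appears in \cite[\S3]{OAI1}.

Finally, let $w\geq0$ be bounded and $g\coloneqq w\max\{r,\eps\}^{-m}$. Then \eqref{eq:R} yields
$$
m\eps^{-m}\int_{\{r<\eps\}}w\leq\int r^{1-m}\big(|\nabla w|+mHw\big).
$$
As $\eps\to0$ the left side tends to $m|\B^m|\Theta(y)w(y)$ for almost every $y$. By (A), the kernel $\dist^{1-m}$ is uniformly bounded in weak $L^{m/(m-1)}$ in each variable. So it maps $L^2$ boundedly into $L^q$ \cite[Thm.~6.36]{folland}. By truncation, it follows that $\cW\subset L^q$ and $Y>0$.

\subsection{Subsolutions}
The infimum $Y$ need not be attained. The next lemma provides a substitute for a minimizer.

\begin{lemma}\label{lem:sub}
There are bounded nonnegative functions $w\in\cW$, with $M\coloneqq\|w\|^q$ arbitrarily close to $Y^{m/2}$, such that
\begin{equation}\label{eq:sub}
E(w,g)\leq\int w^{q-1}g\,d\tilde\nu\qquad\text{for all nonnegative }g\in\cW .
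\end{equation}
\end{lemma}

\begin{proof}
Let $q'\coloneqq q/(q-1)$, and define $G\colon L^{q'}(\tilde\nu)\to\cW$ by $E(G\phi,g)=Y\int\phi g\,d\tilde\nu$. Taking $g=G\phi$ shows that $G$ has norm at most $1$ as a map into $L^q(\tilde\nu)$. Testing with truncations of $G\phi$ shows that $G$ preserves order and, since $\inf H>0$, boundedness.

Fix $t>1$. Since $q>2$, there is $0<\beta<t-1$ with $t\big(\beta/(t-1)\big)^{q-1}\leq\beta/2$. Let $w_0\in\cW$ be bounded and nonnegative with $\|w_0\|=1$, and set $u\coloneqq G(w_0^{q-1})$. Then $E(u)\leq Y$ and $E(u,w_0)=Y$, so $E(u-w_0)\leq E(w_0)-Y$. Thus we may choose $w_0$ so that $t\|u-w_0\|\leq\beta/2$. Set
$$
\mathcal K\coloneqq\{\phi\geq0:\|\phi-tw_0\|\leq\beta\},
\qquad
T\phi\coloneqq t\,G\big(\min\{\phi,w_0\}^{q-1}\big).
$$
On $\{\phi<w_0\}$ we have $(t-1)w_0\leq tw_0-\phi$. So, for $\phi\in\mathcal K$,
$$
\|T\phi-tu\|\leq t\,\big\|w_0\1_{\{\phi<w_0\}}\big\|^{q-1}\leq\beta/2 .
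$$
Hence $T$ maps $\mathcal K$ into itself. Moreover $T$ preserves order, and $T\phi\leq tu\in\mathcal K$. So the iterates $T^i(tu)$ decrease to a bounded fixed point $\phi\in\mathcal K$. Then $w\coloneqq(tY)^{1/(q-2)}\phi$ satisfies \eqref{eq:sub}, and $M=(tY)^{m/2}\|\phi\|^q\to Y^{m/2}$ as $t\to1$.
\end{proof}

For such a function $w$, let $\pr\coloneqq w^q\tilde\nu/M$, which is a probability measure, and set
$$
\rho\coloneqq w^{1/k},\qquad
S(x,y)\coloneqq\tau(y)^{1/k}\rho(x)\rho(y)\dist(x,y)^2 .
$$
On the unit sphere, with $w=\tau=1$, the function $S$ is the squared chord length and has mean $2$.

\begin{lemma}\label{lem:moment}
With the essential supremum taken with respect to $\pr$,
$$
\Sigma\coloneqq\esssup_y\int S(x,y)\,d\pr(x)\geq2 .
$$
\end{lemma}

\begin{proof}
Let $z\in X$ be the barycenter of $\rho\,\pr$. Set $I\coloneqq\int\rho\,d\pr$, define $\eps>0$ by $I\eps^2=\int\rho\,r_z^2\,d\pr$, and let $D\coloneqq\eps^2+r_z^2$. The variance inequality \cite[Prop.~4.4]{sturm} states that $\int\rho\,r_y^2\,d\pr\geq I\,D(y)$ for all $y$. Hence $\tau^{1/k}\rho\,ID\leq\Sigma$ almost everywhere. Note that $M\pr=\tau^{1/k}\rho^2w^2\nu$, and $E(w)\leq M$ by \eqref{eq:sub}. So \eqref{eq:hardy}, centered at $z$, and Jensen's inequality give
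$$
1\geq\int\frac{4\eps^2}{D^2\tau^{1/k}\rho^2}\,d\pr
\geq\frac{4\eps^2I}{\Sigma}\int\frac{d\pr}{\rho D}
\geq\frac{4\eps^2I}{\Sigma\int\rho D\,d\pr}=\frac2\Sigma. \qedhere
$$
\end{proof}

\subsection{Concentration at a point}
Set
$$
\varphi(t)\coloneqq k\int_0^1\frac{s^{k-1}}{(1+st)^m}\,ds,\qquad
\Lambda\coloneqq\Big(\frac{M^{2/m}}Y\Big)^{q/2},\qquad
\kappa\coloneqq\Big(\frac{\Lambda M}{|\Sph^m|}\Big)^{2/m}.
$$
The function $\varphi$ decreases from $1$ to $0$ on $[0,\infty)$, and $\varphi(t)\leq1-2kt+Ct^2$.

\begin{lemma}\label{lem:monotone}
For $\pr$-almost every $y$ and all $a>0$,
\begin{equation}\label{eq:laplace}
\int\varphi\big(aS(x,y)\big)\,d\pr(x)\geq(\Lambda+4\kappa a)^{-k}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(t)\coloneqq\varphi(t)-(1+t)^{-2k}$. Then
\begin{equation}\label{eq:ode}
\varphi+\frac{t\varphi'}k=(1+t)^{-m},\qquad\chi+\frac{t\chi'}k=t^2(1+t)^{-m}.
\end{equation}
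The second equation gives $\chi(t)=kt^2\int_0^1s^{k+1}(1+st)^{-m}ds\geq0$. For $b>0$ and $r=r_y$, put
$$
t\coloneqq b\rho r^2,\qquad v\coloneqq w(1+t)^{-k},\qquad g\coloneqq w^2\chi(t)/r^2 .
$$
Then $v$, $g$, and $w\varphi(t)$ are $\C^1$ functions of $(w,r)$, and so lie in $\cW$. Where $w,r>0$, write $\xi\coloneqq\nabla w/w$ and $\zeta\coloneqq-2k\nabla r/r$. Since $\nabla t=t(\xi-\zeta)/k$,
\begin{align*}
|\nabla v|^2&=w^2(1+t)^{-m}|\xi+t\zeta|^2,\\
\langle\nabla w,\nabla(w\varphi)\rangle&=w^2\Big(\big(\varphi+\tfrac{t\varphi'}k\big)|\xi|^2-\tfrac{t\varphi'}k\langle\xi,\zeta\rangle\Big),\\
2k\big(mg|\nabla r|^2+r\langle\nabla r,\nabla g\rangle\big)&=w^2\Big(\big(\chi+\tfrac{t\chi'}k\big)|\zeta|^2-\big(2\chi+\tfrac{t\chi'}k\big)\langle\xi,\zeta\rangle\Big).
\end{align*}
By \eqref{eq:ode}, the first line is the sum of the other two. All three left sides vanish almost everywhere on $\{w=0\}$. Also $v^2=w^2\varphi-r^2g$. Since $k+1=m/2$, \eqref{eq:green} and \eqref{eq:sub} now yield
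$$
E(v)\leq E(w,w\varphi)\leq MQ(b),\qquad\text{where}\qquad Q(b)\coloneqq\int\varphi(b\rho r^2)\,d\pr .
$$
On the other hand $\|v\|^q=MN(b)$, where $N(b)\coloneqq\int(1+b\rho r^2)^{-m}d\pr$. So the definition of $Y$ gives $N\leq\Lambda Q^{1+1/k}$, while $N=Q+bQ'/k$ by \eqref{eq:ode}. For $Z\coloneqq Q^{-1/k}$ these relations imply
$$
Z-bZ'\leq\Lambda,\qquad Z\leq(\Lambda/N)^{2/m}.
$$
The first says that $(Z-\Lambda)/b$ is nondecreasing.

Now let $y$ be a Lebesgue point of $\rho$ and $\tau$ with $\rho(y)>0$ and $\Theta(y)\geq\tau(y)$. Restrict the integral defining $N$ to $\{r\leq sb^{-1/2}\}$, and let first $b$ and then $s$ tend to infinity. Since $\int_{\R^m}(1+|x|^2)^{-m}dx=2^{-m}|\Sph^m|$, we obtain
$$
\liminf_{b\to\infty}b^{m/2}N(b)\geq\frac{|\Sph^m|}{2^mM}\big(\rho^{m/2}\tau^{1/k}\Theta\big)(y)\geq\frac{|\Sph^m|}{2^mM}\big(\tau^{1/k}\rho\big)^{m/2}(y).
$$
Hence $(Z-\Lambda)/b\leq4\kappa/(\tau^{1/k}\rho)(y)$ for all $b$. Taking $b=a\,(\tau^{1/k}\rho)(y)$ gives \eqref{eq:laplace}.
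\end{proof}

\subsection{The inequality}
\begin{proof}[Proof of Theorem~\ref{thm:H} for $m\geq3$]
Take a sequence of functions $w$ as in Lemma~\ref{lem:sub} with $M\to Y^{m/2}$. Then $\Lambda\to1$ and $\kappa\to\kappa_0\coloneqq Y/|\Sph^m|^{2/m}$. We claim that eventually $S\leq C$ almost everywhere with respect to $\pr\times\pr$. All constants in this proof are independent of $w$. It suffices to bound $s(x,y)\coloneqq\rho(x)\rho(y)\dist(x,y)^2$, which is comparable to $S$.

Fix $a$ so small that the right side of \eqref{eq:laplace} is eventually at least $7/8$. Since $\varphi$ decreases from $1$ to $0$, there is $C_1$ with $\pr\{s(\cdot,y)>C_1\}\leq1/4$ for almost every $y$.

Next, if $\rho(x)\leq\rho(y)$ and $s(x,y)\leq c$, then $\rho(x)\leq\rho(y)\min\{1,\delta^2/r_y(x)^2\}$, where $\delta\coloneqq\sqrt c/\rho(y)$. As $w^q=\rho^m$, it follows from (A) that these points $x$ have $\pr$-measure at most $C\rho(y)^m\delta^m=Cc^{m/2}$. By symmetry, we may thus fix $c>0$ with $(\pr\times\pr)\{s\leq c\}<1/4$.

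So for almost all $y$, $y'$ there are $x$, $x'$ with $s(x,x')>c$ such that $s\leq C_1$ on $\{x,x'\}\times\{y,y'\}$. Ptolemy's inequality holds in CAT(0) spaces, by the four-point condition \cite[II.1.11]{BH}. Multiplying it by $(\rho(x)\rho(x')\rho(y)\rho(y'))^{1/2}$ gives
$$
\sqrt{s(x,x')s(y,y')}\leq\sqrt{s(x,y)s(x',y')}+\sqrt{s(x,y')s(x',y)}\leq2C_1 .
$$
Hence $s(y,y')\leq4C_1^2/c$, which proves the claim.

Now \eqref{eq:laplace}, the bound on $\varphi$, and Lemma~\ref{lem:moment} yield
$1-4ka+Ca^2\geq(\Lambda+4\kappa a)^{-k}$ for all $a>0$. In the limit,
$$
1-4ka+Ca^2\geq(1+4\kappa_0a)^{-k}\geq1-4k\kappa_0a .
$$
Letting $a\to0$ gives $\kappa_0\geq1$. Finally, by H\"older's inequality,
$$
|\Sph^m|^{2/m}\,\tilde\nu(\Gamma)^{2/q}\leq E(1)=\int H^2\leq\Big(\int\frac{H^m}\tau\Big)^{2/m}\tilde\nu(\Gamma)^{2/q}. \qedhere
$$
\end{proof}

\section{Transition to a Limit Surface}\label{sec:limit}

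Here we construct the surface to which Theorem~\ref{thm:H} will be applied. Let $f$ be as in Theorem~\ref{thm:main}. Replacing $X$ by a ball which contains $f(P)$, we may assume that $X$ is bounded.

\subsection{The minimizing sequence}\label{sec:sequence}
Fix $c>\gamma$ and $p>0$. For a homotopy which starts at $f$, let $v_\sigma$ be the volume swept by $\sigma$, $a_\sigma$ be the final area of $\sigma$, and $A\coloneqq\sum a_\sigma$. With $A_0\coloneqq\sum|f|_\sigma$, set
\begin{equation}\label{eq:Psi}
\Psi(v,a)\coloneqq\sum_\sigma\exp\Big(p\big(v_\sigma+cA^{1/m}a_\sigma-cA_0^{1/m}|f|_\sigma\big)\Big).
\end{equation}
For the stationary homotopy, $\Psi$ is the number $N_0$ of $m$-simplices of $P$. Choose a minimizing sequence of homotopies with $\Psi\leq N_0$, and let $f_j$ be their final maps. Their data $(v,a)$ are bounded, so we may assume that they converge. From now on $v_\sigma$, $a_\sigma$, and $A$ denote the limits.

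Our aim is to show that $A=0$. So for the rest of this section suppose that $A>0$. Let $\theta_\sigma>0$ be the multiples of $\partial\Psi/\partial v_\sigma$ at the limit which are normalized by $\sum\theta_\sigma a_\sigma=A$. Set
$$
\tau_\sigma\coloneqq\theta_\sigma+\frac1m,\qquad h\coloneqq\frac1{cA^{1/m}}.
$$
Then at the limit $d\Psi$ is a positive multiple of $\sum(h\theta_\sigma\,dv_\sigma+\tau_\sigma\,da_\sigma)$. Moreover $\Psi$ is smooth nearby, and is increasing in each variable. So there are $C$ and $\eta_j\to0$ with the following property. Suppose that in some homotopy starting at $f_j$ each $\sigma$ sweeps at most $\beta_\sigma$, and its area increases by at most $\alpha_\sigma\in\R$. If $|\alpha|+|\beta|\leq1/C$, then
\begin{equation}\label{eq:minimal}
-\sum\tau_\sigma\alpha_\sigma\leq h\sum\theta_\sigma\beta_\sigma+C\big(|\alpha|+|\beta|\big)^2+\eta_j .
\end{equation}
Let $\mu_j\coloneqq\mu_{f_j}$ and $\nu_j\coloneqq\nu_{f_j}$, with the weights $\tau_\sigma$.

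\subsection{Compactness}
First we show that the area cannot disperse. The choice of balls follows Gromov \cite{gromov} and Wenger \cite{wenger}.

\begin{lemma}\label{lem:thick}
There are $c_1,s_0>0$ such that, for each $0<s\leq s_0$,
$$
\mu_j\big\{x:\mu_j(B_s(x))<c_1(s/10)^m\big\}\to0 .
$$
\end{lemma}

\begin{proof}
Let $c_1<|\B^m|$, and suppose that this set has measure at least $\delta>0$ for infinitely many $j$. By \eqref{eq:kirchheim}, for almost every $x$ in it there is a largest $t\in(0,s]$ with $\mu_j(B_t(x))\geq c_1t^m$. Then $t<s/10$, and so
$$
\mu_j(B_{2t}(x))\leq c_1(2t)^m,\qquad\mu_j(B_{10t}(x))\leq10^m\mu_j(B_t(x)).
$$
Apply Lemma~\ref{lem:surgery} at $x$, with radii $t$ and $3t/2$, $\lambda=1$, and small $\eps$. Then $L,W\leq Cc_1t^{m-1}$, so $n'\leq Cc_1^{m/(m-1)}t^m$. Also $n\geq\mu_j(B_t(x))/m\geq c_1t^m/m$. Fix $c_1$ so small that $n'\leq n/2$.

By the covering lemma \cite[Thm.~1.2]{heinonen}, there is a disjoint family of the balls $B_{2t}(x)$ such that the balls $B_{10t}(x)$ cover almost all of our set. The corresponding numbers $n$ are each at most $Cs^m$, and have sum at least $\delta/C$. So we may select finitely many of the balls such that the sum $\bar n$ of their numbers $n$ satisfies $\delta'\leq\bar n\leq Cs^m$, where $\delta'>0$ is independent of $j$. Perform the surgeries in all of these balls. Then \eqref{eq:minimal} gives
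$\bar n/2\leq Cs\bar n+C\bar n^2+\eta_j$.
If $s_0$ is small, this fails for large $j$.
\end{proof}

By a diagonal argument, there are $i_j\to\infty$ and Borel sets $\Gamma_j\subset X$, with $\mu_j(X\setminus\Gamma_j)\to0$, such that $\mu_j(B_s(x))\geq c_1(s/10)^m$ for $x\in\Gamma_j$ and $s=2^{-i}s_0$, $0\leq i\leq i_j$.

From now on, limits in $j$ are taken along a fixed nonprincipal ultrafilter. The ultrapower $\hat X$ of $X$ is a CAT(0) space \cite[II.3.10]{BH}. For each $y\in\hat X$, fix a sequence $y_j\in X$ which represents it. Let $\Gamma\subset\hat X$ be the closure of the set of limits of sequences $x_j\in\Gamma_j$. The lower bound on $\mu_j(B_s(x))$ limits the number of disjoint balls of any given radius centered on $\Gamma$. So $\Gamma$ is compact.

\subsection{The limit measures}
Let $\cA$ be the algebra of expressions $\phi=\chi(r_{y^1},\dots,r_{y^l})$, where $\chi$ is smooth and $y^i\in\hat X$. We write $\phi\geq0$ if $\chi\geq0$. Replacing $y^i$ by $y^i_j$ gives uniformly Lipschitz functions $\phi_j$ on $X$, and $\lim_j\sup_{\Gamma_j}|\phi_j|\leq\sup_\Gamma|\phi|$. So, by the theorems of Stone--Weierstrass and Riesz, there are measures $\mu_\sigma$ on $\Gamma$, of mass $a_\sigma$, with
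$$
\int\phi\,d\mu_\sigma=\lim_j\int_\sigma\phi_j ,
$$
where the integrals on the right are those induced by $f_j$. In the same way, any uniformly bounded sequence of functions on $\sigma$ has a weak limit in $L^\infty(\mu_\sigma)$. Weak limits preserve inequalities. By concavity, the weak limit of square roots is at most the square root of the weak limit.

Let $\langle\nabla r_y,\nabla r_z\rangle_\sigma$ be the weak limit of $\langle\nabla r_{y_j},\nabla r_{z_j}\rangle$. Define $\mu$, $\theta$, $\tau$, $\nu$, and $\langle\cdot,\cdot\rangle$ by
\begin{gather*}
\mu\coloneqq\sum\mu_\sigma,\qquad\theta\mu\coloneqq\sum\theta_\sigma\mu_\sigma,\qquad\tau\coloneqq\theta+\frac1m,\qquad\nu\coloneqq\tau\mu,\\
\langle\nabla r_y,\nabla r_z\rangle\,\nu\coloneqq\sum\tau_\sigma\langle\nabla r_y,\nabla r_z\rangle_\sigma\,\mu_\sigma .
\end{gather*}
We extend the last pairing to $\cA$ by the chain rule. It is pointwise nonnegative, and $|\nabla r_y|\leq1$. Insert Lemma~\ref{lem:radial}(ii) in \eqref{eq:minimal}, take the limit in $j$, divide by $t$, and let $t\to0$. This yields, for $r=r_y$ and $0\leq g\in\cA$,
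\begin{equation}\label{eq:R0}
\int\big(mg+r\langle\nabla r,\nabla g\rangle\big)\,d\nu\leq h\sum\theta_\sigma\int gr\sqrt{1-|\nabla r|_\sigma^2}\,d\mu_\sigma\leq h\int gr\,d\nu .
\end{equation}

\begin{lemma}\label{lem:AB}
Conditions (A) and (B) hold in $\hat X$, with $\cW$ the completion of $\cA$. Furthermore, for $y\in\Gamma$,
\begin{equation}\label{eq:excess}
\int_{B_s(y)}\frac{1-|\nabla r_y|^2}{r_y^m}\,d\nu\leq e^{hs}\frac{\nu(B_s(y))}{s^m}-|\B^m|\Theta(y).
\end{equation}
\end{lemma}

\begin{proof}
We first run the usual monotonicity argument \cite{allard}. Let $\chi\geq0$ be smooth, nonincreasing, and zero on $[1,\infty)$. With $g=\chi(r/s)$, \eqref{eq:R0} gives
$$
\frac d{ds}\Big(e^{hs}s^{-m}\int\chi(r/s)\,d\nu\Big)\geq s^{-m-2}\int r\,|\chi'(r/s)|\big(1-|\nabla r|^2\big)\,d\nu .
$$
Integrate in $s$, and let $\chi$ tend to the indicator function of $(-\infty,1)$. We find that $e^{hs}s^{-m}\nu(B_s(y))$ is nondecreasing, and \eqref{eq:excess} holds. This gives the density and the upper bound in (A). The lower bound follows from the choice of $\Gamma_j$.

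For (B), regard gradients as elements of the Hilbert space obtained by completing the finite sums $\sum b_i\nabla r_{y^i}$, $b_i\in L^\infty(\nu)$. We must show that if $\phi^i\in\cA$, $\phi^i\to0$ in $L^2(\nu)$, and $\nabla\phi^i\to\xi$, then $\xi=0$. This also shows that $\nabla\phi$ depends only on the function $\phi|_\Gamma$.

Let $0\leq g\in\cA$. Apply \eqref{eq:R0} to $\eps g\,(1\pm\sin(\phi^i/\eps))$, whose gradients converge to $\eps\nabla g\pm g\xi$. Letting $i\to\infty$ and then $\eps\to0$ gives $\int gr\langle\nabla r,\xi\rangle\,d\nu=0$. Since $g$ is arbitrary and $\nu$ has no atoms, $\langle\nabla r_y,\xi\rangle=0$ almost everywhere for each $y$. Hence $\xi=0$. The chain rule passes to the completion by dominated convergence.
\end{proof}

\subsection{Tangent planes}
Different simplices may converge to the same part of $\Gamma$. The next lemma says, in effect, that their tangent planes then agree.

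\begin{lemma}\label{lem:tangent}
For each $z\in\hat X$ we have $|\nabla r_z|_\sigma\geq|\nabla r_z|$, $\mu_\sigma$-almost everywhere. Consequently \eqref{eq:R} holds with $H\coloneqq h\theta/(m\tau)$.
\end{lemma}

\begin{proof}
Otherwise there are $\alpha<\beta$ and a Borel set $V$, with $\mu_\sigma(V)>0$, on which $|\nabla r_z|_\sigma<\alpha$ and $|\nabla r_z|>\beta$. By the theorems of Lebesgue and Egorov, there are $c_2>0$ and a compact set $V'\subset V$ with $\mu_\sigma(V')>0$ such that, uniformly for $y\in V'$, the right side of \eqref{eq:excess} tends to zero with $s$, and $\mu_\sigma(V\cap B_s(y))\geq c_2s^m$ for small $s$. Fix $0<\eps<1$ with $(\beta-\eps)/(1+\eps)\geq(\alpha+\beta)/2$.

Suppose that $x,y\in V'$ satisfy $r_z(x)-r_z(y)>\beta d$, where $d\coloneqq\dist(x,y)$. Then $r_z-r_z(y)\geq r_y(\alpha+\beta)/2$ on $B_{\eps d}(x)$. By Lemma~\ref{lem:radial}(iii),
$$
r_z-r_z(y)\leq r_y\Big(|\nabla r_z|_\sigma+\sqrt{1-|\nabla r_y|^2_\sigma}\,\Big)
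$$
holds $\mu_\sigma$-almost everywhere. So $1-|\nabla r_y|_\sigma^2\geq(\beta-\alpha)^2/4$ at $\mu_\sigma$-almost every point of $V\cap B_{\eps d}(x)$. Hence, for small $d$, the left side of \eqref{eq:excess} with $s=2d$ is at least $\tau_\sigma c_2(\eps/2)^m(\beta-\alpha)^2/4$. This is impossible once $d$ is small enough.

Thus $r_z$ is $\beta$-Lipschitz on a compact set $V''\subset V'$ with $\mu_\sigma(V'')>0$. So on $V''$ it agrees with $\phi\coloneqq\min_{y\in V''}(r_z(y)+\beta r_y)$. Since $\phi$ is a uniform limit of finite minima, weak compactness gives $\phi\in\cW$ and $|\nabla\phi|\leq\beta$. Hence $|\nabla r_z|\leq\beta$ almost everywhere on $V''$, a contradiction.

Now \eqref{eq:R0} gives \eqref{eq:R} for $0\leq g\in\cA$. For $0\leq g\in\cW$, approximate $g$ by elements of $\cA$, compose these with a smooth nonnegative function of bounded derivative which equals $t+\eps$ for $t\geq0$, and let $\eps\to0$.
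\end{proof}

\subsection{Density}
It remains to check that $\Gamma$ is covered at least once.

\begin{lemma}\label{lem:density}
$\Theta\geq\tau$ almost everywhere.
\end{lemma}

\begin{proof}
Let $y$ be a Lebesgue point of $\tau$, and $\Theta\coloneqq\Theta(y)>0$. Then $\mu$ has density $\Theta_0\coloneqq\Theta/\tau(y)$ at $y$. Fix $\lambda>0$ and $0<\delta<1$. Apply Lemma~\ref{lem:surgery} to $f_j$ at $y_j$, with small $s$, $s'=(1+\delta)s$, and $\eps=1/j$. By (A), $\lim_jn\leq Cs^m$. If $n'\leq n$, then \eqref{eq:minimal} gives $n-n'\leq Csn+Cn^2+\eta_j$. So in any case
$$
(1-Cs)\,\nu\{r_y<s\}\leq\lim_jn' .
$$
Divide $L$ and $W$ by $|\Sph^{m-1}|s^{m-1}$, and take the limit in $j$. Then let $s\to0$, and finally $\delta\to0$, along subsequences. By \eqref{eq:slice} and \eqref{eq:new}, we obtain numbers $\ell,\ell'\geq0$ with
$$
\lambda\ell+\ell'\leq\lambda\Theta_0+\Theta,\qquad\Theta\leq\psi(\ell)\,\ell' .
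$$
Since $\psi\leq1$, we have $\ell'\geq\Theta$, and so $\ell\leq\Theta_0$. Hence $\Theta\leq\psi(\Theta_0)(\lambda\Theta_0+\Theta)$. Letting $\lambda\to0$ gives $\psi(\Theta_0)=1$, that is, $\Theta_0\geq1$.
\end{proof}

\section{Proof of the Isoperimetric Inequality}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the minimizing sequence of Section~\ref{sec:sequence}, and suppose that $A>0$. By Lemmas~\ref{lem:AB}, \ref{lem:tangent}, and~\ref{lem:density}, Theorem~\ref{thm:H} applies, and yields
$$
|\Sph^m|\leq\Big(\frac hm\Big)^m\int\Big(\frac\theta\tau\Big)^md\mu .
$$
Apply the arithmetic--geometric mean inequality to $m$ copies of $\theta/m$ and one copy of $1/m$, whose sum is $\tau$. This gives
$$
\Big(\frac\theta\tau\Big)^m\leq\Big(\frac m{m+1}\Big)^{m+1}\tau .
$$
Since $\int\tau\,d\mu=(m+1)A/m$, we obtain
$$
|\Sph^m|\leq\Big(\frac h{m+1}\Big)^mA=\Big(\frac\gamma c\Big)^m|\Sph^m|,
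$$
which contradicts $c>\gamma$. So $A=0$.

Now follow the $j$th homotopy by a contraction of $f_j$ along geodesics. Since $X$ is bounded and the areas of $f_j$ tend to zero, so does the additional swept volume, by Lemma~\ref{lem:radial}(i). Each term of \eqref{eq:Psi} is at most $N_0$. So the resulting contractions $F_j$ of $f$ satisfy
$$
|F_j|_\sigma\leq cA_0^{1/m}|f|_\sigma+\frac{\log N_0}p+o(1)
$$
for every $\sigma$. Since $\gamma A_0^{1/m}=R/(m+1)$, we obtain \eqref{eq:main} by choosing $c$ close to $\gamma$, then $p$ large, and then $j$ large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chains}]
The singular simplices of $T$ and their faces form a finite $\Delta$-complex. Its second barycentric subdivision is a simplicial complex $P$, which is mapped into $X$ with total area $\Size T$. Let $F$ be given by Theorem~\ref{thm:main}. The prism operator of $F$ sends $T$ to a chain of mass $\sum|g_i|\,|F|_i$, where $|F|_i$ is the volume swept by the $i$th simplex of $T$. Up to sign, its boundary differs from $T$ by a cycle supported at a point, which bounds a chain of zero mass. Summing \eqref{eq:main} with the weights $|g_i|$ completes the proof.
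\end{proof}

\begin{note}
Theorem~\ref{thm:main} also gives \eqref{eq:classical} in spaces which branch. Let $X$ be a piecewise Euclidean CAT(0) complex of dimension $m+1\geq3$. Suppose that each $(m+1)$-cell lies in the support of some locally finite $(m+1)$-cycle, with coefficients in some abelian group. This holds in Euclidean buildings, and whenever each $m$-cell lies in an even number of $(m+1)$-cells. Let $\Omega$ be a finite union of $(m+1)$-cells, and $\partial\Omega$ be the union of the $m$-cells which $\Omega$ shares with the remaining $(m+1)$-cells. If a contraction of $\partial\Omega$ missed an interior point $x$ of a cell of $\Omega$, then it would complete the part in $\Omega$ of a cycle through $x$ to a compact cycle with nonzero class in $H_{m+1}(X,X\setminus\{x\})$. This is impossible, since $X$ is contractible. So every contraction of $\partial\Omega$ covers $\Omega$, and \eqref{eq:classical} follows.
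\end{note}

\begin{note}
We do not know whether Theorem~\ref{thm:main} holds for $m=1$, that is, for graphs. The argument of Section~\ref{sec:H} does not apply in that case, which is why the induction starts from the weaker Lemma~\ref{lem:sphere}. We have also not treated negative curvature bounds, or the case of equality in \eqref{eq:main}. For domains and integral cycles, equality is characterized in \cite{OAI1,lytchak}.
\end{note}

\end{document}
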